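\documentclass[10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\op}{\mathcal{L}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\rd}{\,\mathrm{d}}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{\textbf{The Global Harnack Principle for fast diffusion:\\ geometric characterization and universal\\ convergence in relative error}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study nonnegative solutions of finite mass to the Fast Diffusion Equation $u_t=\op u^m$, $0<m<1$, where $\op$ generates a strongly local Dirichlet form. This covers Caffarelli-Kohn-Nirenberg weights, measurable coefficients, Riemannian manifolds and Carnot groups.

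We prove that \emph{the fundamental solutions are comparable to Barenblatt profiles} (Global Harnack Principle) \emph{if and only if the Poincar\'e inequality holds and volumes grow with an exponent smaller than $2/(1-m)$}. This is a nonlinear counterpart of the theorem of Grigor'yan and Saloff-Coste on Gaussian bounds.

Under these two conditions we obtain matching pointwise bounds for every solution, an Aronson-B\'enilan estimate with no curvature assumption, and uniqueness of the fundamental solution. A solution converges to the latter uniformly in relative error exactly when its datum satisfies an integral tail condition, and then it does so at a power rate. For symmetric, time-independent measurable coefficients this answers a question of Bonforte and Simonov. In periodic and random media the limit is the explicit Barenblatt solution of the homogenized equation.
\end{abstract}

\noindent{\sc Keywords.} Fast diffusion; Global Harnack Principle; Poincar\'e inequality; Measurable coefficients; Convergence in relative error.

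\noindent{\sc Mathematics Subject Classification.} 35K67, 35B40, 35B45, 31C25, 58J35.

\section{Introduction and Main Results}

This paper concerns the shape and the large time behaviour of nonnegative solutions to
\begin{equation}\label{FDE}\tag{FDE}
\partial_tu=\op u^m,\qquad 0<m<1,
\end{equation}
in a medium that need not be homogeneous or smooth. Throughout, $\alpha:=1/(1-m)$.

If $\op=\Delta$ on $\RR^d$ and $m>(d-2)/d$, a point mass evolves into the explicit Barenblatt solution, which is comparable to $\big(t/(r(t)+|x|)^2\big)^\alpha$ for a suitable radius $r(t)$. Solutions with thin initial tails stay between two such profiles. This is the Global Harnack Principle (GHP) of \cite{BV}. They also converge to the Barenblatt solution uniformly in relative error (UREC), see \c{}\cite{V03}. Bonforte and Simonov \cite{BS} identified the exact class $\XX$ of data with these two properties, also in the presence of Caffarelli-Kohn-Nirenberg (CKN) weights.

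The known proofs of convergence use the explicit profile, invariance under dilations, or an entropy. All three are lost once the coefficients are merely measurable. In \cite[Section 1.3]{BS} it is left open whether the fundamental solution then governs the large time behaviour at all. We are led to two questions.
\begin{center}
\textit{$Q_1$: In which media do point masses evolve into profiles of Barenblatt shape?}\\[1mm]
\textit{$Q_2$: In such a medium, which solutions approach the fundamental one, in what sense, and how fast?}
\end{center}

For the heat equation, the analogue of $Q_1$ has a celebrated answer: two-sided Gaussian bounds hold if and only if the measure is doubling and the Poincar\'e inequality holds \cite{G,SC92,St}. We show that the answer to $Q_1$ is the same, with one restriction: the doubling exponent must be smaller than $2\alpha$. No further assumption is needed for $Q_2$. In every such medium, UREC holds exactly for the data in a tail space $\XX$, with a power rate.

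\subsection{The setting and the statement of the Main Results}

\noindent\textbf{The medium.} Let $\Omega$ be a connected, noncompact, locally compact, separable metrizable space, with a Radon measure $\mu$ of full support. Let $(\mathcal E,\FF)$ be a strongly local regular Dirichlet form on $\LL^2(\mu)$, with generator $\op$, which has a carr\'e du champ:
\[
\mathcal E(f,g)=\int\nabla f\cdot\nabla g\rd\mu .
\]
We assume that the intrinsic distance $\dd$ is finite, induces the topology and has compact closed balls. Then $\dd$ is geodesic, $|\nabla\dd(x,\cdot)|\le1$, and the product and chain rules hold, see \cite{St}. Nothing essential is lost by thinking of a complete weighted manifold, or of $\dv(a(x)\nabla\,\cdot\,)$ on $\RR^d$. Equations and inequalities involving $\op$ are meant weakly, for functions in $\FF_{\rm loc}$.

Put $V(x,r)=\mu(B(x,r))$. The two geometric conditions are the following. There are $N<2\alpha$, $C_D$, $C_P$ and $K_P\ge1$ such that, for all $x\in\Omega$, $0<r\le R$ and $f\in\FF$,
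\begin{gather}
V(x,R)\le C_D\,(R/r)^N\,V(x,r),\label{D}\tag{D$_m$}\\
\min_{c\in\RR}\int_{B(x,r)}|f-c|^2\rd\mu\le C_P\,r^2\int_{B(x,K_Pr)}|\nabla f|^2\rd\mu .\label{P}\tag{P}
\end{gather}
Since $2\alpha>2$, we may and do take $N>2$. On $\RR^d$, condition \eqref{D} means $m>(d-2)/d$.

\medskip\noindent\textbf{Solutions.} For $f\in\LL^1_+(\mu)$, let $S(t)f$ be the minimal solution of \eqref{FDE}, that is, the increasing limit of the solutions to the Dirichlet problems on an exhaustion by balls. Its standard properties are listed in Appendix \ref{app.S}. By a \emph{solution} we mean a map $u:(0,\infty)\to\LL^1_+(\mu)$ with $u(t)=S(t-s)u(s)$ for $0<s<t$. Its \emph{datum} is the finite measure $\nu$ if $u(t)\mu\to\nu$ against bounded continuous functions as $t\to0$. A \emph{fundamental solution} with pole $y$ and mass $M$ is a solution with datum $M\delta_y$.

\medskip\noindent\textbf{The answer to $Q_1$.}

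\begin{thm}[Geometric characterization of the GHP]\label{thm1}
Let $0<m<1$. The following are equivalent.
\begin{itemize}
\item[(i)] Conditions \eqref{D} and \eqref{P} hold.
\item[(ii)] There are a constant $C_0$ and a jointly measurable family $\BB_y(t,x)$, $y\in\Omega$, of fundamental solutions with pole $y$ and unit mass, with the following property. For all $y\in\Omega$ and $t>0$ there is $r=r_y(t)>0$ such that
\begin{equation}\label{GHP}
\frac1{C_0}\left(\frac t{(r+\dd(x,y))^2}\right)^\alpha\le\BB_y(t,x)\le C_0\left(\frac t{(r+\dd(x,y))^2}\right)^\alpha\qquad\text{for a.e. }x\in\Omega .
\end{equation}
\end{itemize}
In this case $V(y,r)\,(t/r^2)^\alpha\asymp1$.
\end{thm}

In (ii) the radius is not prescribed, and no volume appears. The theorem shows that the GHP survives any bounded, uniformly elliptic change of the coefficients. It also shows that the GHP for one exponent $m$ implies the GHP for every larger exponent, as well as Gaussian bounds for the heat kernel.

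\medskip\noindent\textbf{Bounds for all solutions.} Define the critical mass of a ball, and the first radius at which a datum $\nu\ne0$ reaches it:
\[
\omega_t(x,r):=V(x,r)\Big(\frac t{r^2}\Big)^\alpha,\qquad
\ell_\nu(t,x):=\inf\big\{r>0:\ \nu(B(x,r))\ge\omega_t(x,r)\big\}.
\]
Under \eqref{D} we have $0<\ell_\nu<\infty$.

\begin{thm}[Universal bounds and Aronson-B\'enilan estimate]\label{thm2}
Assume \eqref{D} and \eqref{P}. Every solution with datum $\nu\neq0$ conserves mass, is continuous on $(0,\infty)\times\Omega$, and satisfies there
\begin{gather}
\frac1C\left(\frac t{\ell_\nu(t,x)^2}\right)^\alpha\le u(t,x)\le C\left(\frac t{\ell_\nu(t,x)^2}\right)^\alpha,\label{univ}\\
-\frac Ct\,u\le\partial_tu\le\frac\alpha t\,u .\label{AB}
\end{gather}
The constant $C$ depends only on $m$ and on the constants in \eqref{D} and \eqref{P}.
\end{thm}

Formula \eqref{univ} treats thin and fat tails at once. The upper bound in \eqref{AB} is due to B\'enilan and Crandall \cite{BC}. The lower bound is the estimate of \cite{AB} on $\RR^d$, extended in \cite{LNVV} to nonnegative Ricci curvature. Those proofs rest on Bochner's formula, which is not available here.

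\medskip\noindent\textbf{The space $\XX$ and the answer to $Q_2$.} Fix $o\in\Omega$. For a finite measure $\nu\ge0$ set
\[
|\nu|_\XX:=\sup_{R>0}\frac{R^{2\alpha}}{V(o,R)}\,\nu\big(\Omega\setminus B(o,R)\big),\qquad \XX:=\{\nu:|\nu|_\XX<\infty\}.
\]
For CKN weights this is the tail condition of \cite{BS}. Let $r_M(t):=\inf\{r>0:\omega_t(o,r)\le M\}$.

\begin{thm}[Characterization of the UREC, with a rate]\label{thm3}
Assume \eqref{D} and \eqref{P}. For every $M>0$ there is exactly one fundamental solution $\BB(t,x;M)$ with pole $o$ and mass $M$. Let $u$ be a solution whose datum $\nu$ has mass $M$.
\begin{itemize}
\item[(a)] If $\nu\in\XX$, then for all $t>0$ with $t\ge|\nu|_\XX^{1-m}$,
\begin{equation}\label{rate}
\left\|\frac{u(t)}{\BB(t;M)}-1\right\|_{\LL^\infty(\Omega)}\le C\left(\frac{|\nu|_\XX^{1-m}}t\right)^\delta .
\end{equation}
Here $C$ and $\delta>0$ depend only on $m$ and on the constants in \eqref{D} and \eqref{P}.
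\item[(b)] If $\nu\notin\XX$, the left-hand side of \eqref{rate} is infinite for every $t>0$.
\item[(c)] In both cases, as $t\to\infty$, $\|u(t)-\BB(t;M)\|_{\LL^1(\mu)}\to0$, and $u(t)/\BB(t;M)\to1$ uniformly on $B(o,Kr_M(t))$ for every $K>0$.
\end{itemize}
\end{thm}

\begin{cor}[Measurable coefficients and homogenization]\label{cor}
Let $a(x)$ be a bounded, measurable, symmetric, uniformly elliptic matrix on $\RR^d$, $d\ge2$. Let $\gamma<d$, $\sigma=2+\beta-\gamma>0$, $n=2(d-\gamma)/\sigma$ and $1-2/\max\{n,d\}<m<1$. Then Theorems \ref{thm2} and \ref{thm3} hold for
\[
\partial_tu=|x|^\gamma\dv\big(|x|^{-\beta}a(x)\nabla u^m\big),\qquad\mathrm d\mu=|x|^{-\gamma}\mathrm dx,\qquad o=0 .
\]
Suppose moreover that $\beta=\gamma=0$ and that $a(\lambda\,\cdot)$ $G$-converges to a constant matrix $\bar a$ as $\lambda\to\infty$. This is the case for periodic media, and almost surely for stationary ergodic ones. Let $\overline\BB$ be the explicit Barenblatt solution of $\partial_tu=\dv(\bar a\nabla u^m)$ with the mass of $\nu$. Then $\|u(t)/\overline\BB(t)-1\|_{\LL^\infty(\RR^d)}\to0$ if and only if $\nu\in\XX$.
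\end{cor}

\subsection{Related results, method and limitations}

\noindent\textit{Related results.} On $\RR^d$, convergence to the Barenblatt solution goes back to \cite{FK}. Rates, also in relative error and with CKN weights, are found in \cite{CV,KM,BBDGV,BS,BDNS,BDNS2}. For singular equations with measurable coefficients on $\RR^d$, local Harnack inequalities are proved in \cite{DGV}, and two-sided bounds for fundamental solutions in \cite{RVV}. Local bounds with CKN weights are in \cite{BS19}. Thus the direct implication in Theorem \ref{thm1} extends estimates known in these cases. On manifolds, see \cite{GS} for upper bounds for doubly nonlinear equations, and \cite{GPZ} for the large time behaviour of the heat equation. To our knowledge the converse implication in Theorem \ref{thm1} is new, and so are \eqref{AB} for measurable coefficients and Theorem \ref{thm3} outside the explicit models.

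\medskip\noindent\textit{Method.} We obtain pointwise bounds by integrating in time and using elliptic estimates, an idea close to the Green function method of \cite{BE}. The difference of two solutions solves a linear equation whose density depends on time, so the linear Harnack inequality does not apply to it. We get around this with a local form of one of the contractions of Chmaycem, Jazar and Monneau \cite{CJM}. Its exponent $(1+m)/(1-m)$ exceeds $N/2$, which allows a Moser iteration; a similar use of integral bounds on $\partial_tu/u$ appears in \cite{JX}. Finally we trap the solution between two fundamental solutions and reduce the gap by a fixed factor each time $t$ doubles. In the core the gain comes from the mass of the gap, and in the tail it comes from a small shift in time.

\medskip\noindent\textit{Limitations.} The exponent $\delta$ is not sharp, and in the explicit models the works above give more precise rates. The operator $\op$ is linear, symmetric and independent of time. The question in \cite{BS} was asked for general fluxes $A(t,x,u,\nabla u^m)$. In that generality the answer is negative, see Subsection \ref{ssec.counter}. We do not treat the intermediate case of monotone, time-dependent fluxes.

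\medskip\noindent\textbf{Organization of the paper.} Section \ref{sec2} proves \eqref{univ}, and Section \ref{sec3} proves \eqref{AB} together with a positivity lemma for differences. Section \ref{sec4} contains the proof of Theorem \ref{thm3} and of the direct part of Theorem \ref{thm1}. The converse is in Section \ref{sec5}, and the examples are in Section \ref{sec6}. The Appendix collects the standard tools, labelled (S1)--(S3) and (L1)--(L4).

\medskip\noindent\textbf{Notations.} Constants $c,C$ depend only on $m$ and on the constants in the hypotheses, unless other dependences are indicated. We write $A\asymp B$ if $cB\le A\le CB$, and $\avg_B$ for the mean over $B$. Space integrals are taken with respect to $\mu$, and suprema are essential until continuity is proved. Condition \eqref{D} gives, for $r\le R$,
\begin{equation}\label{omega}
\omega_t(x,R)\le C\Big(\frac rR\Big)^{2\alpha-N}\omega_t(x,r),\qquad
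\int_{\Omega\setminus B(x,R)}\Big(\frac t{\dd(x,\cdot)^2}\Big)^\alpha\le C\omega_t(x,R).
\end{equation}
To \emph{normalize at $(t,x,R)$} means to replace $|\nabla f|^2$ by $R^2|\nabla f|^2$, $\mu$ by $\mu/V(x,R)$, and $u(s)$ by $(t/R^2)^{-\alpha}u(ts)$. This preserves the equation and all the hypotheses, and reduces matters to $t=R=V(x,1)=1$.

\section{Data of finite mass. Universal pointwise bounds}\label{sec2}

By (S1) and (S2), $\lambda u(\lambda^{m-1}t)\ge u(t)$ for $\lambda\ge1$. Equivalently, as in \cite{BC},
\begin{equation}\label{BC}
t\mapsto t^{-\alpha}u(t)\quad\text{is nonincreasing for every solution }u .
\end{equation}
The first lemma uses no geometric assumption. It will take the place of the estimate of Herrero and Pierre \cite{HP}.

\begin{lem}[Flux through an annulus]\label{flux}
Let $u$ be a solution with $u(s)$ bounded. Suppose that $u\le K(t/R^2)^\alpha$ on $[s,t]\times(B(y,4R)\setminus B(y,R))$, and let $\eta_R=\min\{1,(3-\dd(y,\cdot)/R)_+\}$. Then
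\[
\Big|\int(u(t)-u(s))\,\eta_R\Big|\le C(K)\,\omega_t(y,4R).
\]
\end{lem}
\begin{proof}
Let $A=(t/R^2)^\alpha$ and $W=\int_s^tu^m$, so that $\op W=u(t)-u(s)$. On the annulus, $W\le CtA^m=CR^2A$ and $|\op W|\le CA$. Caccioppoli's inequality bounds the integral of $|\nabla W|^2$ over $B(y,3R)\setminus B(y,2R)$ by $CR^2A^2V(y,4R)$. The quantity to be estimated is $|\int\nabla W\cdot\nabla\eta_R|$, and the Cauchy-Schwarz inequality concludes.
\end{proof}

From now until the end of Section \ref{sec4} we assume \eqref{D} and \eqref{P}. In the next three lemmas $u=S(\cdot)u_0$. By monotone approximation we may assume in their proofs that $u_0$ is bounded.

\subsection{Upper bounds}

\begin{lem}\label{up0}
If $u_0=0$ on $B(x,R)$, then $u(t)\le C(t/R^2)^\alpha$ on $B(x,R/2)$ for all $t>0$.
\end{lem}
\begin{proof}
Normalize at $(t,x,R)$, and let $Y=\int_0^1(1-s)u^m(s)\rd s$. By \eqref{BC}, $Y\ge c\,u^m(1)$. By (S3) and Jensen's inequality,
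\[
\op Y=\int_0^1u(s)\rd s\ge Y^{1/m}\qquad\text{in }B(x,1).
\]
Let $\eta$ be a cutoff in $B(x,1)$, equal to $1$ on $B(x,3/4)$, and let $k=2(1+m)/(1-m)$. Testing with $Y\eta^k$ and using H\"older's inequality,
\[
\int Y^{1+1/m}\eta^k\le C\int Y^2\eta^{k-2}|\nabla\eta|^2\le C\Big(\int Y^{1+1/m}\eta^k\Big)^{\frac{2m}{1+m}} .
\]
Hence $\int_{B(x,3/4)}Y\le C$. As $\op Y\ge0$, (L3) gives $Y\le C$ on $B(x,1/2)$.
\end{proof}

\begin{lem}\label{up}
If $\int_{B(x,R)}u_0\le K\omega_t(x,R)$, then $u(t)\le C(K)(t/R^2)^\alpha$ on $B(x,R/8)$.
\end{lem}
\begin{proof}
Normalize at $(t,x,R)$, and let $v$ be the solution with datum $u_0\chi_{\Omega\setminus B(x,1)}$. Then $\|u(s)-v(s)\|_{\LL^1}\le K$. So Lemma \ref{up0} yields $\int_{B(x,1/2)}u(s)\le C$ for $s\le1$.

Let $H(\sigma)$ be the supremum of $u^m$ on $[1-\sigma,1]\times B(x,\sigma)$. Take $1/8\le\sigma<\sigma'\le1/4$ and put $h=\sigma'-\sigma$. Let $s\in[1-\sigma,1]$, $z\in B(x,\sigma)$ and $0<r\le h$. By \eqref{BC}, the function $W=\int_{s-h}^su^m$ satisfies $W\ge ch\,u^m(s)$. Moreover
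\[
-\op W\le H(\sigma')^{1/m}\quad\text{in }B(z,r),\qquad \avg_{B(z,r)}W\le Chr^{-Nm},
\]
where the last bound follows from Jensen's inequality and $V(z,r)\ge cr^N$. By (L3),
\[
H(\sigma)\le Cr^{-Nm}+Cr^2h^{-1}H(\sigma')^{1/m}.
\]
Choose $r=\min\{h,(\varepsilon hH(\sigma')^{1-1/m})^{1/2}\}$, with $\varepsilon$ small. Then
\[
H(\sigma)\le\tfrac14H(\sigma')+Ch^{-Nm}+Ch^{-Nm/2}H(\sigma')^{N/(2\alpha)} .
\]
Since $N<2\alpha$, Young's inequality gives $H(\sigma)\le\frac12H(\sigma')+Ch^{-k}$ for some $k$. By \eqref{iter}, $H(1/8)\le C$.
\end{proof}

\subsection{Conservation of mass and lower bounds}

\begin{lem}\label{low}
The mass of $u$ is constant. If $\int_{B(x,R)}u_0\ge\frac12\omega_t(x,R)$, then $u(t)\ge c(t/R^2)^\alpha$ on $B(x,R)$.
\end{lem}
\begin{proof}
If $u_0$ has compact support, Lemma \ref{up0} allows us to apply Lemma \ref{flux} for all large radii. Since $\omega_t(y,4R)\to0$ as $R\to\infty$, mass is conserved. The general case follows by $\LL^1$ contraction.

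Now normalize at $(t,x,R)$. By comparison we may assume that $u_0$ is bounded, is supported in $B(x,1)$ and has mass $1/4$. Let $s\in[1,2]$. By Lemma \ref{up0}, $u(s)\le C\dd(x,\cdot)^{-2\alpha}$ outside $B(x,2)$. So by \eqref{omega} we can fix $K$ with $\int_{B(x,K)}u(s)\ge1/8$. By Lemma \ref{up}, $u(s)\le C$ on $B(x,2K)$.

For a.e.\ such $s$, \eqref{BC} gives $\op u^m\le\alpha u\le Cu^m$ in $B(x,2K)$. Thus $-\op u^m+(C+1)u^m\ge u^m$ there, and (L4) implies
\[
\inf_{B(x,K)}u^m(s)\ge c\int_{B(x,K)}u^m(s)\ge c\int_{B(x,K)}u(s)\ge c .
\]
Finally, $u(1)\ge2^{-\alpha}u(s)$.
\end{proof}

\noindent\textbf{Proof of \eqref{univ}.} Let $u$ have datum $\nu$, and put $\ell=\ell_\nu(t,x)$. We have $\nu(B(x,3\ell/4))<\omega_t(x,3\ell/4)$. So for small $s$, Lemma \ref{up} applies to $u(s)$ with $R=\ell/2$. There is also $R\in[\ell,2\ell)$ with $\nu(B(x,R))\ge\omega_t(x,R)$. So for small $s$, Lemma \ref{low} applies to $u(s)$ with this radius. Letting $s\to0$, we find $u(t)\asymp(t/\ell^2)^\alpha$ a.e.\ on $B(x,\ell/16)$.

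By \eqref{omega}, $\ell_\nu(t,x)\le\ell_\nu(2t,x)\le C\ell_\nu(t,x)$. Therefore
\begin{equation}\label{cyl}
u\asymp(t/\ell^2)^\alpha\qquad\text{on }[t/4,2t]\times B(x,c\ell),\qquad\ell=\ell_\nu(t,x).
\end{equation}
This is \eqref{univ}, once we know that $u$ is continuous. We prove continuity in the next section.\qed

\section{Differences of solutions. The Aronson-B\'enilan estimate}\label{sec3}

In the two lemmas of this section, $V(x,1)=1$ and $Q_\sigma=(2-\sigma,2+\sigma)\times B(x,\sigma)$. The functions $u,v$ solve \eqref{FDE} in $Q_1$ with the regularity stated in (S3), and
\[
\Lambda^{-1}\le u\le v\le\Lambda\qquad\text{in }Q_1 .
\]
Constants may depend on $\Lambda$. Put
\[
h=v^m-u^m,\qquad\rho=\frac1m\int_0^1\big(\theta v^m+(1-\theta)u^m\big)^{\frac1m-1}\rd\theta .
\]
Then $\rho h=v-u$, and hence
\begin{equation}\label{lin}
\rho\,\partial_th=\op h-(\partial_t\rho)\,h,\qquad\rho\asymp1,\qquad|\partial_t\rho|\le C(|\partial_tu|+|\partial_tv|).
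\end{equation}
To use \eqref{lin} we need to control $\partial_t\rho$. The starting point is an estimate in which no time derivative of $u$ or $v$ is left over.

\subsection{An integral estimate and the bound on the time derivative}

\begin{lem}\label{Lp}
Let $p=(1+m)/(1-m)$. Then $\displaystyle\sup_{|t-2|<1/2}\|(v-u)(t)\|_{\LL^p(B(x,1/2))}\le C\iint_{Q_1}(v-u)$.
\end{lem}
\begin{proof}
Let $z=(v/u)^{1-m}-1$ and $\zeta=(v/u)^m=(1+z)^{m\alpha}$. Note that $z\asymp v-u$ and $p-1=2m\alpha$. Direct computations give
\begin{gather*}
\partial_t\big(v^{1-m}-u^{1-m}\big)^p=(1+m)\,\frac{z^{p-1}}\zeta\,\big(u^m\partial_tv-v^m\partial_tu\big),\\
\nabla\Big(\frac{z^{p-1}}\zeta\Big)\cdot\nabla\zeta=(m\alpha)^2\,\frac{2+z}{(1+z)^2}\,z^{p-2}|\nabla z|^2 .
\end{gather*}
Let $\psi\in\FF$ be bounded, with compact support in $B(x,1)$. Testing the equation of $v$ with $\psi u^m$ and that of $u$ with $\psi v^m$, we get
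\[
\int\psi\,\big(u^m\partial_tv-v^m\partial_tu\big)=-\int u^{2m}\,\nabla\psi\cdot\nabla\zeta .
\]
Take $\psi=z^{p-1}\zeta^{-1}\eta^2$, with $\eta$ a space-time cutoff. If $p<2$, first replace $z^{p-1}$ by $\min\{z^{p-1},\varepsilon^{p-2}z\}$ and then let $\varepsilon\to0$, using dominated convergence in the time term and Fatou's lemma in the gradient term. Since $v^{1-m}-u^{1-m}\asymp z$, Young's inequality leads to
\begin{equation}\label{energy}
\sup_t\int z^p\eta^2+\iint|\nabla z^{p/2}|^2\eta^2\le C\iint z^p\big(|\nabla\eta|^2+|\partial_t\eta|\big).
\end{equation}
By \eqref{parsob}, with $\chi=1+2/N$,
\[
\|z\|_{\LL^{p\chi}(Q_\sigma)}\le C(\sigma'-\sigma)^{-2/p}\|z\|_{\LL^p(Q_{\sigma'})}\qquad(\tfrac12\le\sigma<\sigma'\le1).
\]
By \eqref{self}, $\|z\|_{\LL^p(Q_{3/4})}\le C\|z\|_{\LL^1(Q_1)}$. One more use of \eqref{energy} ends the proof.
\end{proof}

For a solution $u$ we set
\begin{equation}\label{bg}
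b(t):=t^{-\alpha}u(t),\qquad g:=1-(1-m)\,\frac{t\,\partial_tu}u=-(1-m)\,t\,\partial_t\log b\ \ge0 .
\end{equation}

\begin{prop}\label{propg}
Let $u$ be a solution such that $u(s)$ is bounded for every $s>0$. Suppose that $\Lambda^{-1}\le(t/R^2)^{-\alpha}u\le\Lambda$ on $[t/4,2t]\times B(x,R)$. Then, a.e.\ in a neighbourhood of $(t,x)$,
\[
g\le C(\Lambda)\sup_{B(x,R)}\log\frac{b(t/2)}{b(2t)} .
\]
\end{prop}
\begin{proof}
Normalize at $(t/2,x,R)$, and call $E$ the supremum in the statement. Then $E\le C$. Integrating \eqref{bg} in time gives $\iint_{Q_1}g\le CE$.

For $\lambda>1$ close to $1$, the function $v(s)=\lambda u(\lambda^{m-1}s)$ is a solution and $v\ge u$. As $\lambda\downarrow1$, the quotient $(v-u)/(\lambda-1)$ tends to $ug$ in $\LL^2(Q_1)$, because $\partial_tu\in\LL^2$. By Lemma \ref{Lp}, $ug$ is bounded by $C$ in $\LL^\infty_t\LL^p_x(Q_{1/2})$. Hence so is $\partial_tu$.

It follows that $\partial_t\rho$ is bounded in $\LL^\infty_t\LL^p_x(Q_{1/3})$, uniformly for $\lambda$ close to $1$. Now
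\[
p=2\alpha-1>\alpha>N/2 .
\]
So Lemma \ref{mean} applies to \eqref{lin}, and $\sup_{Q_{1/4}}(v-u)\le C\iint_{Q_1}(v-u)$. Divide by $\lambda-1$ and let $\lambda\downarrow1$.
\end{proof}

\noindent\textbf{End of the proof of Theorem \ref{thm2}.} For bounded data, \eqref{cyl} and Proposition \ref{propg} give $0\le g\le C$, which is \eqref{AB}.

For a general solution, apply this to the data $\min\{u(s),j\}$, and let $j\to\infty$ and then $s\to0$. The bound \eqref{AB} passes to the limit. So does the identity $\op u^m=\partial_tu$, because its right-hand side is locally bounded and Caccioppoli's inequality applies.

On the cylinder in \eqref{cyl} we now have $|\op u^m|\le C\ell^{-2}u^m$. By (L3) and \eqref{AB}, $u$ has a continuous representative, and
\begin{equation}\label{holder}
\Big|\frac{u(t,x')}{u(t,x)}-1\Big|\le C\Big(\frac{\dd(x,x')}{\ell_\nu(t,x)}\Big)^{\delta_1}\qquad\text{if }\dd(x,x')\le c\,\ell_\nu(t,x).
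\end{equation}
The proof is complete.\qed

\subsection{Positivity of ordered differences}

The point of the next lemma is that its conclusion is linear in $\varepsilon$. The proof is Moser's logarithmic argument \cite{Mo}.

\begin{lem}\label{pos}
Assume also that $|\partial_tu|+|\partial_tv|\le\Lambda$ in $Q_1$. Suppose that, for every $t\in(1,3)$, $v(t)-u(t)\ge\varepsilon$ on a subset of $B(x,1/4)$ of measure at least $\Lambda^{-1}$. Then $v-u\ge\kappa\varepsilon$ in $Q_{1/4}$, where $\kappa>0$ does not depend on $\varepsilon$.
\end{lem}
\begin{proof}
Now $|\partial_t\rho|\le C$. By \eqref{lin}, for $C$ large and any $\iota>0$, the function $k=Ce^{Ct}h/\varepsilon+\iota$ satisfies $\rho\,\partial_tk\ge\op k$. Moreover $k\ge1$ on the given subsets.

Let $G(s)=s-1-\log s$ for $s\le1$, and $G(s)=0$ for $s\ge1$. Then $G'\le0$ and $G''\ge(G')^2$. So $f=G(k)$ satisfies
\[
\rho\,\partial_tf\le\op f-|\nabla f|^2 .
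\]
Test with $\eta^2$, where $\eta=(1-\frac43\dd(x,\cdot))_+$. The function $y(t)=\int\rho f\eta^2$ satisfies
\[
y'+\tfrac12\int|\nabla f|^2\eta^2\le C(1+y).
\]
At each time, $f$ vanishes on a set of measure at least $\Lambda^{-1}$ on which $\eta\ge2/3$. So (L2) gives $y^2\le C\int f^2\eta^2\le C\int|\nabla f|^2\eta^2$. Thus $y'\le C-cy^2$, and $y\le C$ for $t\ge3/2$, whatever the value of $y(1)$.

By Lemma \ref{mean}, $f\le C$ in $Q_{1/4}$, that is, $k\ge c$ there. The constants do not depend on $\iota$, and we let $\iota\to0$.
\end{proof}

\section{Data in $\XX$. Global Harnack Principle and convergence in relative error}\label{sec4}

We write $D(x)=\dd(o,x)$. By \eqref{omega}, $\omega_t(o,r_M(t))\asymp M$, and $r_k(s)\asymp r_M(t)$ whenever $k\asymp M$ and $s\asymp t$.

\subsection{The Global Harnack Principle}

\begin{prop}\label{ghp}
Let $u$ have datum $\nu\in\XX$, of mass $M>0$. Then, for all $t>0$ with $t\ge|\nu|_\XX^{1-m}$,
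\begin{equation}\label{ghp1}
u(t,x)\asymp\left(\frac t{(r_M(t)+D(x))^2}\right)^\alpha\qquad\text{for all }x\in\Omega .
\end{equation}
\end{prop}
\begin{proof}
Put $r=r_M(t)$ and $R=r+D(x)$. By \eqref{univ} we must show that $\ell_\nu(t,x)\asymp R$. The assumption on $t$ says that $\nu(\Omega\setminus B(o,s))\le\omega_t(o,s)$ for all $s>0$.

\textit{Lower bound for $\ell_\nu$.} We claim that $\nu(B(x,R/4))\le C\omega_t(x,R)$. If $D(x)\le r$, this holds because $M\asymp\omega_t(x,R)$. If $D(x)>r$, the ball does not meet $B(o,D(x)/2)$, and $\omega_t(o,D(x)/2)\asymp\omega_t(x,R)$. The claim and \eqref{omega} give $\nu(B(x,s))<\omega_t(x,s)$ for all $s\le cR$.

\textit{Upper bound for $\ell_\nu$.} The ball $B(x,KR)$ contains $B(o,Kr)$. For a large constant $K$, \eqref{omega} gives
\[
\nu(B(x,KR))\ge M-\omega_t(o,Kr)\ge M/2\ge\omega_t(x,KR).\qedhere
\]
\end{proof}

\noindent\textbf{Existence of a fundamental solution.} Let $u_j$ have datum $\nu_j=\chi_{B(o,1/j)}\,\mu/V(o,1/j)$. By \eqref{D}, $|\nu_j|_\XX\to0$. By \eqref{ghp1}, \eqref{AB} and \eqref{holder}, a subsequence converges locally uniformly, and in $\LL^1$ at each positive time.

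The limit $\BB$ is a solution of unit mass which satisfies \eqref{ghp1} for all $t>0$. By \eqref{omega}, its mass outside any fixed ball $B(o,R)$ is $O(t^\alpha)$. So its datum is $\delta_o$. We fix this solution, write $r(t)=r_1(t)$, and set
\[
\BB(t;k):=k\,\BB(k^{m-1}t)=t^\alpha\,b(k^{m-1}t),\qquad b(t):=t^{-\alpha}\BB(t).
\]
By (S2), $\BB(\cdot\,;k)$ is a fundamental solution of mass $k$.

\subsection{The tail of the fundamental solution}

We show that the far field forgets the mass. The limit $t^\alpha\varphi$ below is the analogue of the infinite point source solution of \cite{ChV}.

\begin{prop}\label{tail}
There are $\delta_0>0$ and a function $\varphi\asymp D^{-2\alpha}$ on $\Omega\setminus\{o\}$ such that
\begin{equation}\label{tail1}
0\le\log\frac{\varphi}{b(t)}\le C\Big(\frac{r(t)}D\Big)^{\delta_0}\qquad\text{on }\{D\ge r(t)\}.
\end{equation}
Moreover, if $k,k'\asymp1$ and $s,s'\asymp t$, then on all of $\Omega$
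\begin{equation}\label{tail2}
\Big|\log\frac{\BB(s';k')}{\BB(s;k)}-\alpha\log\frac{s'}s\Big|\le C\Big(\frac{r(t)}{r(t)+D}\Big)^{\delta_0}\Big(\Big|\log\frac{k'}k\Big|+\Big|\log\frac{s'}s\Big|\Big).
\end{equation}
\end{prop}
\begin{proof}
\textit{The limit profile.} By \eqref{BC} and \eqref{ghp1}, as $t\downarrow0$ the function $b(t)$ increases to some $\varphi\asymp D^{-2\alpha}$. Away from $o$ we have $\op\int_0^t\BB^m=\BB(t)$. Divide by $t^\alpha$ and let $t\to0$. The functions involved are locally bounded, so Caccioppoli's inequality justifies the limit. Since $1+m\alpha=\alpha$, we obtain
\[
\op\varphi^m=\alpha\varphi\qquad\text{in }\Omega\setminus\{o\}.
\]
On the other hand, \eqref{BC} gives $\op b^m\le\alpha b$ for a.e.\ $t$. It is enough to prove \eqref{tail1} for such $t$.

\textit{Decay of the relative gap.} On $\{D\ge r(t)\}$ the quotient $q=b^m/\varphi^m$ lies in $[c,1]$. By strict convexity, $1-q^{1/m}\ge(1+c_1)(1-q)$ there, for some $c_1>0$. So $\Psi=\varphi^m-b^m$ satisfies
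\[
\op\Psi\ge\alpha(\varphi-b)\ge(1+c_1)\,\alpha\,\varphi^{1-m}\Psi .
\]
For $R\ge r(t)$, let $H(R)=\sup_{D\ge R}\Psi/\varphi^m\le1$. The function $f=H(R)\varphi^m-\Psi$ is nonnegative on $\{D>R\}$, and there
\[
-\op f+(1+c_1)\,\alpha\,\varphi^{1-m}f\ge c_1\alpha H(R)\,\varphi .
\]
Let $D(x)\ge2R$. On $B(x,D(x)/2)$ we have $\varphi^{1-m}\asymp D(x)^{-2}$. So (L4) gives
\[
f(x)\ge cH(R)D(x)^{2-2\alpha}\ge cH(R)\varphi^m(x).
\]
Thus $H(2R)\le(1-c)H(R)$, and \eqref{tail1} follows by iteration.

\textit{The derivative.} Let $g$ be defined by \eqref{bg} for $u=\BB$. If $D(x)\ge Cr(t)$, apply Proposition \ref{propg} with $R=D(x)/2$, and bound $b(t/2)/b(2t)$ by $\varphi/b(2t)$. At the other points use \eqref{AB}. The result is
\[
|t\,\partial_t\log b|=\alpha g\le C\big(r(t)/(r(t)+D)\big)^{\delta_0}.
\]
Since $\BB(s;k)=s^\alpha b(k^{m-1}s)$, integrating this bound gives \eqref{tail2}.
\end{proof}

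\subsection{Proof of Theorem \ref{thm3}}

\noindent\textbf{Proof of (a) and of uniqueness.} By (S2) we may assume $M=1$. Let $t_0>0$ with $t_0\ge|\nu|_\XX^{1-m}$. We trap $u$ between two shifted fundamental solutions, and then show that the gap contracts when time doubles.

\medskip\noindent\textit{Step 1. The initial trap.} By Proposition \ref{ghp} there is a constant $\lambda\ge e$ with $\lambda^{-1}\BB(t_0)\le u(t_0)\le\lambda\BB(t_0)$. Put $\varepsilon_0=\log\lambda$. For $0<\varepsilon\le\varepsilon_0$ and $t\ge2t_0$, we say that $\mathrm T(t,\varepsilon)$ holds if there are $\tau_\pm\in[0,\lambda\varepsilon t]$, with $\tau_-\le t/2$, such that
\begin{equation}\label{trap}
\underline u(s):=\BB(s-\tau_-;e^{-\varepsilon})\ \le\ u(s)\ \le\ \BB(s+\tau_+;e^{\varepsilon})=:\overline u(s)\qquad\text{for all }s\ge t .
\end{equation}
We have $\lambda^{\pm1}\BB(t_0)=\BB(\lambda^{\pm(1-m)}t_0;\lambda^{\pm1})$. So by comparison $\mathrm T(2t_0,\varepsilon_0)$ holds, with $\tau_+=(\lambda^{1-m}-1)t_0$ and $\tau_-=(1-\lambda^{m-1})t_0$.

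\medskip\noindent\textit{Claim.} There is a constant $\theta>0$ such that $\mathrm T(t,\varepsilon)$ implies $\mathrm T(2t,(1-\theta)\varepsilon)$.

\medskip\noindent\textit{Step 2. A gain in the core.} Assume $\mathrm T(t,\varepsilon)$, and write $r=r(t)$. For $s\in[t,3t]$, the functions $\underline u(s),u(s),\overline u(s)$ are comparable to $\BB(t)$. By \eqref{tail2},
\begin{equation}\label{gap}
\log\big(\overline u(s)/\underline u(s)\big)\le C\varepsilon .
\end{equation}
Let $w$ be either $\overline u-u$ or $u-\underline u$. Then $0\le w(s)\le C\varepsilon\BB(t)$. By conservation of mass, $\int w(s)$ equals $e^\varepsilon-1$ or $1-e^{-\varepsilon}$, so it is at least $c\varepsilon$. By \eqref{omega}, the mass of $w(s)$ outside $B(o,Kr)$ is at most $C\varepsilon K^{N-2\alpha}$.

So for every sufficiently large $K$ we have $\int_{B(o,Kr)}w(s)\ge c\varepsilon/2$. Since also $w(s)\le C\varepsilon/V(o,r)$, it follows that $w(s)\ge c(K)\varepsilon/V(o,r)$ on a subset of $B(o,Kr)$ of measure at least $c(K)V(o,Kr)$. Normalize at $(t,o,4Kr)$. Lemma \ref{pos} applies, thanks to \eqref{AB}, and gives
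\begin{equation}\label{core}
\min\{\overline u-u,\ u-\underline u\}(2t)\ge\kappa(K)\,\varepsilon\,\BB(t)\qquad\text{on }B(o,Kr).
\end{equation}

\medskip\noindent\textit{Step 3. Trading mass for time.} Let $0<\theta\le\min\{1/3,1/(2\varepsilon_0)\}$. Set $\varepsilon'=(1-\theta)\varepsilon$ and $\tau_\pm'=\tau_\pm+\theta\varepsilon t$. These parameters are admissible at time $2t$, because
\[
\tau'_\pm\le\lambda(1+\theta)\varepsilon t\le2\lambda\varepsilon't\qquad\text{and}\qquad\tau'_-\le t .
\]
Let $\underline u^*,\overline u^*$ be the corresponding barriers. By \eqref{tail2}, at time $2t$ both $\log(\overline u^*/\overline u)$ and $\log(\underline u/\underline u^*)$ are at least
\begin{equation}\label{trade}
\theta\varepsilon\Big[c_2-C_2\Big(\frac r{r+D}\Big)^{\delta_0}\Big],
\end{equation}
where $c_2,C_2>0$ do not depend on $K$ or $\theta$.

First fix $K$ so large that Step 2 applies and $C_2K^{-\delta_0}\le c_2$. Outside $B(o,Kr)$ the quantity \eqref{trade} is nonnegative. There $\underline u^*\le\underline u\le u\le\overline u\le\overline u^*$ at time $2t$.

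Inside $B(o,Kr)$, \eqref{trade} gives $\overline u^*\ge\overline u-C\theta\varepsilon\BB(t)$ and $\underline u^*\le\underline u+C\theta\varepsilon\BB(t)$ at time $2t$. Now fix $\theta$ with $C\theta\le\kappa(K)$. By \eqref{core}, $\underline u^*\le u\le\overline u^*$ in this ball as well. Comparison extends the inequalities to all later times, and the Claim is proved.

\medskip\noindent\textit{Step 4. Conclusion.} By induction, $\mathrm T(2^{j+1}t_0,(1-\theta)^j\varepsilon_0)$ holds for all $j\ge0$. By \eqref{trap} and \eqref{tail2},
\[
|\log(u(s)/\BB(s))|\le C(1-\theta)^j\qquad\text{for }s\in[2^{j+1}t_0,2^{j+2}t_0].
\]
On $[t_0,2t_0]$ we use Proposition \ref{ghp}. Hence $\|u(t)/\BB(t)-1\|_\infty\le C(t_0/t)^\delta$ for $t\ge t_0$, where $2^{-\delta}=1-\theta$. Letting $t_0\downarrow|\nu|_\XX^{1-m}$ gives \eqref{rate}. If $\nu=\delta_o$, then $|\nu|_\XX=0$, and so $u=\BB$. This is the uniqueness statement.\qed

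\medskip\noindent\textbf{Proof of (b).} Suppose that $u(t)/\BB(t;M)$ is bounded for some $t$. Then \eqref{univ} and \eqref{ghp1} give $\ell_\nu(t,x)>c'D(x)$ for all $x$, with some $c'\in(0,1)$ depending on $u$ and $t$. Hence $\nu(B(x,c'D(x)))\le\omega_t(x,c'D(x))$ for $x\ne o$.

By doubling, each annulus $B(o,2R)\setminus B(o,R)$ is covered by a bounded number of such balls. So its $\nu$-measure is at most $C'\omega_t(o,R)$, with $C'$ independent of $R$. Summing over dyadic annuli with \eqref{omega}, we get $\nu\in\XX$.\qed

\medskip\noindent\textbf{Proof of (c).} Let $f\ge0$ have compact support and mass $M$. By (a), $\|S(t)f-\BB(t;M)\|_{\LL^1}\to0$. By \eqref{AB}, $\|\BB(t+1;M)-\BB(t;M)\|_{\LL^1}\to0$. So the upper limit of $\|u(t)-\BB(t;M)\|_{\LL^1}$ is at most $\|u(1)-f\|_{\LL^1}$, which is as small as we wish.

For large $t$, the ball $B(o,r_M(t))$ carries at least half of $\nu$. By \eqref{omega}, it follows that $\ell_\nu(t,\cdot)\asymp r_M(t)$ on $B(o,2Kr_M(t))$, with constants depending on $K$. By \eqref{holder}, the functions $u(t)/\BB(t;M)-1$ are then uniformly H\"older continuous on these balls, at the scale $r_M(t)$. The means of their absolute values tend to zero. By doubling, they tend to zero uniformly on $B(o,Kr_M(t))$.\qed

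\medskip\noindent\textbf{Proof of (i)$\Rightarrow$(ii) in Theorem \ref{thm1}.} The point $o$ is arbitrary and the constants do not depend on it. So \eqref{ghp1} gives \eqref{GHP}. If $y\to o$, then $|\delta_y|_\XX\to0$. By \eqref{rate}, $\BB_y$ is therefore continuous in $y$, and the family is jointly measurable.\qed

\section{From the Global Harnack Principle to the geometry}\label{sec5}

\noindent\textbf{Proof of (ii)$\Rightarrow$(i) in Theorem \ref{thm1}.} Here we assume only (ii), and constants depend on $m$ and $C_0$. The volume condition will come from a balance of mass. The Poincar\'e inequality will come from a test function built by superposing fundamental solutions.

\medskip\noindent\textit{Step 1. Volume growth.} Fix $y$, and write $V(R)=V(y,R)$. By \eqref{GHP}, $\BB_y(s)\le C_0(s/\dd(y,\cdot)^2)^\alpha$ for all $s$. So Lemma \ref{flux} applies, and letting $s\to0$ we get
\[
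\Big|1-\int\BB_y(t)\,\eta_R\Big|\le C\omega_t(y,4R)\qquad\text{for all }t,R>0 .
\]
The lower bound in \eqref{GHP} shows that $(1+\dd(y,\cdot))^{-2\alpha}$ is integrable. By dominated convergence, $V(R)R^{-2\alpha}\to0$ as $R\to\infty$. Therefore $\BB_y(t)$ has mass $1$, and its mass outside $B(y,4R)$ is at most $C\omega_t(y,4R)$.

The radius $r_y(t)$ takes arbitrarily small values. Otherwise $\|\BB_y(t)\|_\infty$ would tend to $0$ as $t\to0$, which is impossible for the datum $\delta_y$. Given $R$, choose $t$ with $r_y(t)\le R$ and use the lower bound in \eqref{GHP}. Renaming $4R$ as $R$, we obtain
\[
\int_{\Omega\setminus B(y,R)}\dd(y,\cdot)^{-2\alpha}\le CV(R)R^{-2\alpha}\qquad\text{for all }R>0 .
\]
Let
\[
J(R)=\int\max\{R,\dd(y,\cdot)\}^{-2\alpha}\rd\mu=2\alpha\int_R^\infty V(s)s^{-2\alpha-1}\rd s .
\]
We have shown that $J(R)\asymp V(R)R^{-2\alpha}$. Hence $J\le-CRJ'$ a.e., and $R^\varepsilon J(R)$ is nonincreasing for some $\varepsilon>0$. This is \eqref{D} with $N=2\alpha-\varepsilon$. Moreover
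\begin{equation}\label{radius}
1=\int\BB_y(t)\asymp t^\alpha J(r_y(t))\asymp\omega_t(y,r_y(t)),
\end{equation}
which is the last assertion of the theorem.

\medskip\noindent\textit{Step 2. Approximate symmetry.} Let $R=r_y(t)+\dd(y,z)$. By \eqref{D} and \eqref{radius}, $\omega_t(z,R)\le C\omega_t(y,R)\le C$, and so $r_z(t)\le CR$. Exchanging $y$ and $z$, we see that the profile in \eqref{GHP} is symmetric in its two points, up to a constant factor. Consequently
\begin{equation}\label{sym}
\int\BB_y(t,z)\rd\mu(y)\le C\qquad\text{for all }t>0\text{ and a.e. }z .
\end{equation}

\medskip\noindent\textit{Step 3. A test function.} By (S2), property (ii) is preserved by normalization. So it suffices to prove \eqref{P} on a ball $B=B(x,1)$ with $\mu(B)=1$. Let $A\subset B$ with $\mu(A)\ge1/2$. For $0<s<1/2$, define
\[
\nu_t=\int_A\BB_y(t)\rd\mu(y),\qquad W_s=\int_A\int_s^1\BB_y^m(t)\rd t\rd\mu(y).
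\]
For fixed $s$, the functions $\int_s^1\BB_y^m$ and their images under $\op$ are bounded uniformly in $y\in B$. By Caccioppoli's inequality and Fubini's theorem, $W_s\in\FF_{\rm loc}$ and $\op W_s=\nu_1-\nu_s$.

The following bounds do not depend on $s$ or $A$.
\begin{itemize}
\item By \eqref{sym} and Jensen's inequality, $W_s\le C_1$ on $\Omega$.
\item By \eqref{radius}, $r_y(t)\asymp1$ for $y\in B$ and $t\in[1/2,1]$. Hence $W_s\ge2c_1$ and $\nu_1\ge c$ on $B$.
\item Outside $B(x,2)$ we have $W_s\le C\dd(x,\cdot)^{-2m\alpha}$.
\end{itemize}
So $\psi=(W_s-c_1)_+$ is supported in a ball $B(x,K)$ of fixed radius. By Kato's inequality,
\[
\op\psi\ge(\nu_1-\nu_s)\chi_{\{\psi>0\}}\ge c\chi_B-\nu_s .
\]

\medskip\noindent\textit{Step 4. The Poincar\'e inequality.} Let $F\in\FF\cap C_c(\Omega)$, and let $F_0$ be a median of $F$ on $B$. Let $f$ be $(F-F_0)_+$ or $(F-F_0)_-$, multiplied by a cutoff equal to $1$ on $B(x,K+1)$. Apply Step 3 with $A=B\cap\{f=0\}$, and put $\phi=1+C_1-\psi$.

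Then $1\le\phi\le1+C_1$, $-\op\phi\ge c\chi_B-\nu_s$, and $\nabla\phi=0$ a.e.\ outside $B(x,K)$. Testing with $f^2/\phi$ gives
\[
c\int_Bf^2-\int\nu_sf^2\le\int\Big(2\frac f\phi\nabla f\cdot\nabla\phi-\frac{f^2}{\phi^2}|\nabla\phi|^2\Big)\le\int_{B(x,K)}|\nabla f|^2 .
\]
As $s\to0$, $\int\nu_sf^2\to\int_Af^2=0$, because $f$ is bounded and continuous. Adding the inequalities for the two choices of $f$, we obtain
\[
\int_B|F-F_0|^2\le C\int_{B(x,K)}|\nabla F|^2 .
\]
By density, \eqref{P} holds for all $F\in\FF$.\qed

\section{Examples and a counterexample}\label{sec6}

\subsection{Proof of Corollary \ref{cor}}

\textit{Weights.} In the variable $y=|x|^{\sigma/2-1}x$, the measure $\mu$ is a multiple of $|y|^{n-d}\mathrm dy$. The form $\int|x|^{-\beta}a\nabla f\cdot\nabla f\rd x$ is comparable to $\int|\nabla_yf|^2|y|^{n-d}\mathrm dy$. Since $n>0$, this weight satisfies the Poincar\'e inequality, see \cite[Chapter 15]{HKM}. We take the corresponding weighted Sobolev space as $\FF$.

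The intrinsic distance is comparable to the Euclidean distance in $y$, and $V(y,r)\asymp r^d(r+|y|)^{n-d}$. So \eqref{D} holds exactly when $\max\{n,d\}<2\alpha$. In the range of parameters of \cite{BS} one has $n\ge d$, and this condition is their $m>m_c$.

\medskip\noindent\textit{Homogenization.} By Theorem \ref{thm3}, it is enough to show that $\BB(t)/\overline\BB(t)\to1$ uniformly, and we may take unit mass. Let $1/\vartheta=2-d(1-m)$, so that $r(t)\asymp t^\vartheta$. The function $\BB^\lambda(t,x)=\lambda^d\BB(\lambda^{1/\vartheta}t,\lambda x)$ is the fundamental solution for the matrix $a(\lambda\,\cdot)$.

The bounds \eqref{ghp1}, \eqref{AB} and \eqref{holder} are uniform in $\lambda$. So along subsequences $\BB^\lambda\to v$, locally uniformly and in $\LL^1$ at each positive time, and $v$ has datum $\delta_0$. By the convergence of solutions under $G$-convergence \cite{JKO}, we can pass to the limit in the equation integrated in time:
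\[
\dv\Big(\bar a\nabla\int_s^tv^m\Big)=v(t)-v(s).
\]
Bounded integrable distributional solutions of this equation with constant coefficients are unique \cite{BrC}. Thus $v$ is a fundamental solution in our sense, and $v=\overline\BB$. Consequently $\BB/\overline\BB\to1$ uniformly on $\{|x|\le Kt^\vartheta\}$, for every $K$.

If $|x|>Kt^\vartheta$, with $K$ large, choose $s>t$ with $|x|=Ks^\vartheta$. Applying \eqref{tail1} to both equations gives
\[
\frac{\BB(t,x)}{\overline\BB(t,x)}=\frac{\BB(s,x)}{\overline\BB(s,x)}\,\big(1+O(K^{-\delta_0})\big).
\]
Let $t\to\infty$ and then $K\to\infty$.\qed

\subsection{Manifolds and groups}

A complete noncompact $d$-manifold with nonnegative Ricci curvature satisfies \eqref{P}, and satisfies \eqref{D} when $m>(d-2)/d$, see \cite{SC}. Our results hold there, and for every uniformly equivalent metric. No assumption on the volume growth from below or on the tangent cones at infinity is needed.

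The sub-Laplacian of a Carnot group of homogeneous dimension $Q$ is covered when $m>(Q-2)/Q$, by \cite{J}. In this case uniqueness shows that the fundamental solution is self-similar.

The connected sum of two copies of $\RR^d$, $d\ge3$, has Euclidean volume growth but does not satisfy \eqref{P}. By Theorem \ref{thm1}, the bounds \eqref{GHP} cannot hold there uniformly in the pole, for any $m$.

\subsection{Ellipticity alone is not enough}\label{ssec.counter}

Let $\BB$ be a Barenblatt solution of $\partial_tu=\Delta u^m$ on $\RR^d$, and set
\[
a(t,x,u)=1+\min\Big\{1,\frac{|u-\BB(t,x)|}{|\BB(2t,x)-\BB(t,x)|}\Big\}.
\]
For a.e.\ $(t,x)$ this is a Lipschitz function of $u$ with values in $[1,2]$. Both $\BB(t,x)$ and $\BB(2t,x)$ solve $\partial_tu=\dv(a(t,x,u)\nabla u^m)$, with the same Dirac datum. By scaling, their $\LL^1$ distance is a positive constant. So for general uniformly elliptic fluxes the fundamental solution need not be unique, and no single solution attracts all those of a given mass.

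\section{Appendix}

\subsection{The semigroup}\label{app.S}

The following classical facts use only the symmetry and the Markov property of $\mathcal E$; see \cite{BrS,CP} and \cite[Chapters 5 and 10]{V07}.
\begin{itemize}
\item[(S1)] $S$ is a strongly continuous semigroup on $\LL^1_+(\mu)$. It does not increase the $\LL^1$ and $\LL^\infty$ norms, and $\|(S(t)f-S(t)g)_+\|_{\LL^1}\le\|(f-g)_+\|_{\LL^1}$.
\item[(S2)] $S(t)(\lambda f)=\lambda S(\lambda^{m-1}t)f$ for $\lambda>0$.
\item[(S3)] If $f$ is also bounded and $u=S(\cdot)f$, then $|\nabla u^m|\in\LL^2((0,\infty)\times\Omega)$ and $\partial_tu\in\LL^2((s,\infty)\times\Omega)$ for $s>0$. Moreover $\op u^m=\partial_tu$ for a.e.\ $t$. In particular, $\op\int_s^tu^m=u(t)-u(s)$ for $0\le s<t$.
\end{itemize}
On a ball, they follow from the implicit scheme $u_k-\tau\op u_k^m=u_{k-1}$ with Dirichlet conditions, each step of which is a strictly convex minimization problem. Testing with approximations of the sign function gives the contraction. Testing with $u_k^m$ and with $u_k^m-u_{k-1}^m$ gives the two bounds in (S3). These estimates do not depend on the ball, and pass to the monotone limit.

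\subsection{Linear estimates}

Assume \eqref{D} and \eqref{P}, and let $B=B(x,r)$. The following facts are proved in \cite{St,BM}; see also \cite[Chapter 5]{SC} and \cite{HS}.
\begin{itemize}
\item[(L1)] If $f\in\FF$ has compact support in $B$, then $\big(\avg_B|f|^{2N/(N-2)}\big)^{(N-2)/N}\le C\avg_B(r^2|\nabla f|^2+f^2)$.
\item[(L2)] If $\eta=(1-\dd(x,\cdot)/r)_+$, then $\min_{c\in\RR}\int|f-c|^2\eta^2\le Cr^2\int|\nabla f|^2\eta^2$.
\item[(L3)] Let $f\ge0$ be bounded and let $A\ge0$ be a constant. If $-\op f\le A$ in $B$, then $\sup_{B(x,r/2)}f\le C(\avg_Bf+r^2A)$. If $|\op f|\le A$ in $B$, then $\osc_{B(x,\theta r)}f\le C\theta^{\delta_1}(\sup_Bf+r^2A)$ for $\theta\le1/2$, with $\delta_1>0$.
\item[(L4)] If $f\ge0$ and $-\op f+Kr^{-2}f\ge F\ge0$ in $B(x,2r)$, then $\inf_Bf\ge c(K)\,r^2\avg_BF$.
\end{itemize}
Statement (L4) follows by comparison with the Dirichlet resolvent of $B(x,2r)$. Indeed, the Dirichlet heat kernel of this ball is at least $c/V(x,r)$ on $B\times B$ for times in $[r^2,2r^2]$.

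\subsection{A mean value inequality with a time-dependent density}

We use the iteration lemma \cite[Lemma 6.1]{Gi}: if $H\ge0$ is bounded on $[\sigma_0,\sigma_1]$, then
\begin{equation}\label{iter}
H(\sigma)\le\tfrac12H(\sigma')+\frac A{(\sigma'-\sigma)^k}\ \text{ for all }\sigma<\sigma'\quad\Longrightarrow\quad H(\sigma_0)\le\frac{C(k)A}{(\sigma_1-\sigma_0)^k}.
\end{equation}
Let $Q_\sigma$ be as in Section \ref{sec3}, let $f$ be bounded, and let $1\le p<q\le\infty$. H\"older's and Young's inequalities, together with \eqref{iter}, give
\begin{equation}\label{self}
\|f\|_{\LL^q(Q_\sigma)}\le\frac{C\|f\|_{\LL^p(Q_{\sigma'})}}{(\sigma'-\sigma)^k}\ \text{ for }\sigma_0\le\sigma<\sigma'\le\sigma_1\quad\Longrightarrow\quad\|f\|_{\LL^q(Q_{\sigma_0})}\le C'\|f\|_{\LL^1(Q_{\sigma_1})} .
\end{equation}
If $F$ has compact support in $B(x,1)$ at each time and $\chi=1+2/N$, then (L1) and H\"older's inequality give
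\begin{equation}\label{parsob}
\iint|F|^{2\chi}\le C\Big(\sup_t\int F^2\Big)^{2/N}\iint\big(|\nabla F|^2+F^2\big).
\end{equation}

\begin{lem}\label{mean}
Let $0<\sigma_0<\sigma_1\le1$ and $p>N/2$. Let $f\ge0$ be bounded, with $|\nabla f|,\partial_tf,\partial_t\rho\in\LL^2_{\rm loc}$. Suppose that in $Q_{\sigma_1}$
\[
\rho\,\partial_tf\le\op f+Pf,\qquad\Lambda^{-1}\le\rho\le\Lambda,\qquad\sup_t\big\||P|+|\partial_t\rho|\big\|_{\LL^p(B(x,\sigma_1))}\le\Lambda .
\]
Then $\sup_{Q_{\sigma_0}}f\le C\iint_{Q_{\sigma_1}}f$, where $C$ depends also on $\Lambda,p,\sigma_0,\sigma_1$.
\end{lem}
\begin{proof}
For $q\ge2$ put $F=f^{q/2}$, and test with $qf^{q-1}\eta^2$, where $\eta$ is a space-time cutoff. This gives
\[
\frac{\mathrm d}{\mathrm dt}\int\rho F^2\eta^2+c\int|\nabla(F\eta)|^2\le q\int(|P|+|\partial_t\rho|)F^2\eta^2+C\int F^2\big(|\nabla\eta|^2+|\partial_t\eta|\big).
\]
Since $p>N/2$, H\"older's inequality, (L1) and Young's inequality bound the first term on the right by $\frac c2\int|\nabla(F\eta)|^2+Cq^k\int F^2\eta^2$, for some $k$. By \eqref{parsob},
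\[
\|f\|_{\LL^{q\chi}(Q_\sigma)}\le\big(Cq^k(\sigma'-\sigma)^{-2}\big)^{1/q}\|f\|_{\LL^q(Q_{\sigma'})}.
\]
Iterating over $q=2\chi^j$ gives $\sup_{Q_\sigma}f\le C(\sigma'-\sigma)^{-(N+2)/2}\|f\|_{\LL^2(Q_{\sigma'})}$. Now apply \eqref{self}.
\end{proof}

\end{document}
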